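\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}

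\begin{document}

\title[Uniform perturbations via dilations]{Uniform perturbations of arbitrarily many almost commuting observables via dilation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely many selfadjoint contractions, each of which commutes with all but $D$ of the others, and suppose that all commutators have norm at most $\delta$.
We prove that their infinite ampliations lie within $CD\delta^{1/20}$ of commuting selfadjoint operators, where $C$ is a universal constant.
The bound does not depend on the number of operators, and nothing is assumed about their spectra, the form of their commutators or the geometry of their commutation graph.
This is a version of Lin's theorem that holds in the thermodynamic limit.
No ampliation is needed if the C*-algebra generated by the operators contains no nonzero compact operator, and the bound extends to infinite families in a suitable faithful representation.
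\end{abstract}

\maketitle

\section{Dilations and approximate joint spectra}

The idea that observables with small commutators can be replaced by nearby commuting ones goes back to von Neumann.
Lin confirmed it for two selfadjoint matrices \cite{Lin97}, but there are topological obstructions for two operators and for three matrices \cite{KS16,Dav85}.
Haagerup and R{\o}rdam found that, for position and momentum, the obstruction disappears under infinite ampliation \cite{HR95}.
Gao extended this to $d$ operators with scalar commutators \cite{Gao18}.
Gerhold and Shalit used dilations to obtain a bound in which $d$ does not appear, and raised the case $d=\infty$ \cite{GS23}.
For $d$ bounded operators with arbitrary small commutators there is a qualitative theorem of Lin \cite{Lin24}, prompted by a question of Mumford, in which the admissible size of the commutators depends on $d$.

In an extended quantum system the number of observables grows with the volume, while their commutators do not get smaller.
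What stays bounded is the number of observables that fail to commute with a given one.
In this paper we show that this is enough: if that number is at most $D$ and the commutators are at most $\delta$, then the ampliated family is within $CD\delta^{1/20}$ of a commuting one, however many members it has (Theorem~\ref{thm:main}).

Throughout, $G$ is a graph with vertex set $\Lambda$, path metric $\operatorname{dist}$ and all degrees at most $D$, where $D\geq2$.
We write $k\sim l$ for adjacent vertices.
Until Corollary~\ref{cor:main}, $\Lambda$ is finite and Hilbert spaces are separable.
The letter $C$ denotes universal constants, and $T^\infty=T\otimes1$ acts on $\cH^\infty=\cH\otimes\ell^2(\bN)$.
For families $A,B$ indexed by $\Lambda$, we write $A\approx_\varepsilon B$ if there is a unitary $U$ with $\|A_k-U^*B_kU\|\leq\varepsilon$ for all $k$.

\begin{definition}
Let $\delta>0$.
A family $A=(A_k)_{k\in\Lambda}$ of selfadjoint contractions on $\cH$ is \emph{$(G,\delta)$-commuting} if $\|[A_k,A_l]\|\leq\delta$ for $k\sim l$, and $[A_k,A_l]=0$ otherwise.
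For such a family we put $\gamma=3(D^2\delta)^{1/3}$.
The \emph{approximate joint spectrum} $\Sp(A)$ is the compact set of all $\lambda\in[-1,1]^\Lambda$ for which some state $\omega$ on $\cB(\cH)$ satisfies
\[
\omega\bigl((A_k-\lambda_k)^2\bigr)\leq\gamma^2\quad\text{for all }k\in\Lambda .
\]
\end{definition}

We begin by reducing the perturbation problem to a dilation problem.
The first lemma is the absorption argument of \cite[Theorem 2.6]{GPSS21} and \cite{GS23}, in the form that we need.

\begin{lemma}\label{lem:absorb}
Let $A$ and $B$ be families of bounded selfadjoint operators on $\cH$ and $\cK$.
Suppose that $S\colon\cH\to\cK^\infty$ and $T\colon\cK\to\cH^\infty$ are isometries with $\|B_k^\infty S-SA_k\|\leq\alpha$ and $\|A_k^\infty T-TB_k\|\leq\beta$ for all $k$.
Then $A^\infty\approx_{4(\alpha+\beta)}B^\infty$.
\end{lemma}

\begin{proof}
Writing $B^\infty$ as a block matrix with respect to $S\cH\oplus(S\cH)^\perp$, we see that $B^\infty\approx_{2\alpha}A\oplus Y$ for some family $Y$.
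Hence
\[
B^\infty\approx_{2\alpha}A^\infty\oplus Y^\infty\approx_0A^\infty\oplus A^\infty\oplus Y^\infty\approx_{2\alpha}A^\infty\oplus B^\infty .
\]
By symmetry, $A^\infty\approx_{4\beta}A^\infty\oplus B^\infty$.
\end{proof}

\begin{lemma}\label{lem:minimax}
Let $A$ be $(G,\delta)$-commuting and let $\alpha>0$.
Suppose that for all normal positive functionals $(\varphi_k)_{k\in\Lambda}$ on $\cB(\cH)$ with $\sum_k\varphi_k(1)=1$ there are an isometry $W\colon\cH\to\cK$ and a commuting selfadjoint family $L$ on $\cK$, whose joint spectrum is a finite subset of $\Sp(A)$, such that
\begin{equation}\label{eq:goal}
\sum_k\varphi_k\bigl(|L_kW-WA_k|^2\bigr)\leq\alpha^2 .
\end{equation}
Then $A^\infty\approx_{5(\alpha+\gamma)}B$ for a commuting selfadjoint family $B$ with finite joint spectrum.
\end{lemma}

\begin{proof}
Put $\theta=\gamma/8$ and fix a finite $\theta$-net $N\subseteq\Sp(A)$ for the supremum norm.
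The families $E=(E_\lambda)_{\lambda\in N}$ of positive operators on $\cH$ with sum $1$ form a weak-$*$ compact convex set, on which
\[
\Delta_k(E)=\sum_{\lambda\in N}(A_k-\lambda_k)E_\lambda(A_k-\lambda_k)
\]
is affine and weak-$*$ continuous.
Given $\varphi$, move the joint eigenvalues of $L$ into $N$ and compress its spectral projections by $W$.
This gives $E$ with $\sum_k\varphi_k(\Delta_k(E))\leq(\alpha+\theta)^2$.
By the minimax theorem \cite{Sion58}, a single $E$ satisfies this for all $\varphi$, so that $\|\Delta_k(E)\|\leq(\alpha+\theta)^2$ for all $k$.

Define $B_k\epsilon_\lambda=\lambda_k\epsilon_\lambda$ on the standard basis of $\ell^2(N)$, and let $S\xi=\sum_\lambda\epsilon_\lambda\otimes E_\lambda^{1/2}\xi$.
Then $\|B_k^\infty S-SA_k\|^2=\|\Delta_k(E)\|$.
Normal states are weak-$*$ dense in the state space, so for $\lambda\in N$ there is a unit vector $\xi_\lambda\in\cH^\infty$ with $\|(A_k^\infty-\lambda_k)\xi_\lambda\|\leq\gamma+\theta$ for all $k$.
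Now apply Lemma~\ref{lem:absorb} with $T\epsilon_\lambda=\xi_\lambda\otimes\epsilon_\lambda$.
\end{proof}

So far it is not even clear that $\Sp(A)$ is nonempty.
We produce points in it by a variational argument.
A vector $w\in[0,\infty)^\Lambda$ is called \emph{tempered} if $w_l\leq2Dw_k$ whenever $k\sim l$.
For $\sigma>0$ let $g_\sigma(y)=(2\pi\sigma^2)^{-1/4}e^{-y^2/4\sigma^2}$.
This is a unit vector in $L^2(\bR)$, and the position and momentum operators satisfy $\|Qg_\sigma\|=\sigma$ and $\|Pg_\sigma\|=1/(2\sigma)$.

\begin{lemma}\label{lem:repair}
Let $A$ be $(G,\delta)$-commuting, let $w$ be tempered, let $x\in[-1,1]^\Lambda$ and let $\omega_0$ be a state on $\cB(\cH)$.
Then there is $\lambda\in\Sp(A)$ with
\[
\sum_kw_k(\lambda_k-x_k)^2\leq2\sum_kw_k\,\omega_0\bigl((A_k-x_k)^2\bigr).
\]
\end{lemma}

\begin{proof}
By adding a small constant to $w$ and using compactness of $\Sp(A)$, we may assume that $w>0$.
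Let $\omega$ be a state that minimizes the weak-$*$ continuous function
\[
f(\omega)=\sum_kw_k\Bigl(\Var_\omega(A_k)+\omega\bigl((A_k-x_k)^2\bigr)\Bigr),
\]
and put $\lambda_k=\omega(A_k)$.
The asserted inequality follows from $f(\omega)\leq f(\omega_0)$, so it remains to show that $\Var_\omega(A_k)\leq\gamma^2$ for each $k$.

Fix $k$ and put $K_y=g_\sigma(y-A_k)$.
Choose $y\in\bR$ at random with density $\omega(K_y^2)$, and consider the state $\omega_y=\omega(K_y\,\cdot\,K_y)/\omega(K_y^2)$.
By Plancherel's theorem,
\[
\int K_yTK_y\,dy=\int e^{itA_k}Te^{-itA_k}\,|\widehat{g_\sigma}(t)|^2\,dt ,
\]
and hence $|\bE\,\omega_y(T)-\omega(T)|\leq\|[A_k,T]\|/(2\sigma)$.
Apply this to $T=(A_l-\lambda_l)^2$ and to $T=(A_l-x_l)^2$.
When $\omega$ is replaced by $\omega_y$, the $l$-th summand of $f$ grows on average by at most $4w_l\delta/\sigma$ if $l\sim k$, and does not grow on average for the other $l\neq k$.
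In the $k$-th summand the second term is unchanged on average, while
$\bE\Var_{\omega_y}(A_k)\leq\bE\,\omega_y((A_k-y)^2)=\sigma^2$.
Minimality gives
\[
w_k\Var_\omega(A_k)\leq w_k\sigma^2+\frac{4\delta}{\sigma}\sum_{l\sim k}w_l\leq w_k\Bigl(\sigma^2+\frac{8D^2\delta}{\sigma}\Bigr).
\]
Take $\sigma=(D^2\delta)^{1/3}$.
\end{proof}

It is easy to find a commuting dilation of $A$, by measuring the $A_k$ imprecisely one after the other.
The difficulty in \eqref{eq:goal} is to make the outcomes lie in $\Sp(A)$.
In a large system some readings are always wrong, and the list of all readings need not be close to the values of $A$ in any state.
We treat \eqref{eq:goal} as a guessing game.
A hidden vertex $J$ is drawn with probabilities $\varphi_k(1)$, the system is prepared in the corresponding state, and we must name a point of $\Sp(A)$ that is accurate at $J$.
By Lemma~\ref{lem:repair}, it suffices to find a state that agrees with the readings at most vertices, where ``most'' refers to the posterior distribution of $J$.
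We therefore have to keep this posterior from concentrating on the wrong readings.

\section{Posterior distributions on graphs of bounded degree}

This section is purely probabilistic.
It combines two familiar ideas: removing sets of small boundary until every remaining piece expands, as in \cite{KVV04}, and the fact that repeated observations can only rarely reveal much about a variable of bounded entropy, as in \cite{RT12}.
Fix $0<\eta\leq1$ and put
\begin{equation}\label{eq:param}
a=\frac{\eta^2}{144D^4},\qquad R=a^{-3},\qquad\sigma=a\sqrt\eta,\qquad m=\Bigl\lceil\frac{D}{\eta a^3}\Bigr\rceil .
\end{equation}
For a nonempty set $F\subseteq\Lambda$ of finite diameter in $G$, let $r(F)$ be the smallest number in $\{1,2,4,\ldots\}$ that is at least this diameter.
We write $w(F)=\sum_{k\in F}w_k$.

\begin{definition}
A \emph{division} $\cP$ is a collection of disjoint nonempty subsets of $\Lambda$ of finite diameter, called \emph{pieces}, such that no edge joins two different pieces.
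Vertices that lie in no piece are \emph{discarded}.
A division \emph{refines} $\cP$ if each of its pieces is contained in a piece of $\cP$.
Given $w\in(0,\infty)^\Lambda$, a nonempty subset $S$ of a piece $F$ is \emph{cheap} if
\[
r(S)<r(F)\quad\text{and}\quad w(\partial S)\leq\eta\,r(S)^{-1/4}w(S),
\]
where $\partial S$ is the set of vertices of $F\setminus S$ adjacent to $S$.
The division is \emph{$w$-stable} if there are no cheap sets.
\end{definition}

With a division and a tempered $w>0$ we associate a Markov kernel $p$ on $\Lambda$.
If $k\sim l$ and neither is discarded, then
\[
p(k,l)=\frac{q_{kl}}{2D},\qquad q_{kl}=\frac{w_l}{w_k+w_l}.
\]
All other entries off the diagonal are zero.
The kernel preserves each piece and is reversible with respect to $w$.
Its diagonal entries are at least $1/2$, and its nonzero entries are at least $1/(6D^2)$.

\begin{lemma}\label{lem:green}
Let $w>0$ be tempered, and let $F$ be a piece of a $w$-stable division with $r=r(F)\geq R$.
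Then $\sum_{0\leq t<r^2}p^t(k,k)\leq Ca^{-2}$ for all $k\in F$.
\end{lemma}

\begin{proof}
The operator $p$ is a positive contraction on $\ell^2(F,w)$.
Put $f_t=p^t1_{\{k\}}$ and let $1\leq t\leq r/4$.
Every nonempty subset $S$ of the support of $f=f_t$ has diameter at most $2t$, so $r(S)<4t\leq r$.
As $S$ is not cheap,
\[
\sum_{j\in S,\,l\notin S}w_jp(j,l)\geq\frac{w(\partial S)}{6D^2}\geq\theta\,w(S),\qquad\theta=\frac{\eta(4t)^{-1/4}}{6D^2}.
\]
We now follow the proof of Cheeger's inequality.
Integrating over the level sets of $f^2$ and using the Cauchy--Schwarz inequality, we get
\[
\theta\|f\|^2\leq\frac12\sum_{j,l}w_jp(j,l)\,|f(j)^2-f(l)^2|\leq\sqrt2\,\|f\|\,\langle(1-p)f,f\rangle^{1/2}.
\]
Thus $\|f_{t+1}\|^2\leq\langle pf_t,f_t\rangle\leq(1-a/\sqrt t)\|f_t\|^2$, and
\[
p^{2t}(k,k)=\|f_t\|^2/\|f_0\|^2\leq2e^{-a\sqrt t}\qquad(0\leq t\leq r/4).
\]
Since $p^t(k,k)$ is nonincreasing in $t$, the sum in question is at most $4\sum_{t\geq0}e^{-a\sqrt t}+2r^2e^{-a\sqrt r/2}$.
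This is at most $Ca^{-2}$, because $a\sqrt r\geq r^{1/6}$.
\end{proof}

We call $I\subseteq\Lambda$ \emph{separated} if its points have mutual distances at least $3$.
In the next theorem one should think of $b_k^s$ as the error made at the vertex $k$ in the $s$-th round of measurements.

\begin{theorem}\label{thm:posterior}
Let $J$ be a random vertex and let $\cF_0\subseteq\dots\subseteq\cF_m$ be $\sigma$-algebras such that the vectors $w^s_k=\bP(J=k\mid\cF_s)$ are strictly positive and tempered.
Let $\cP_s$ be an $\cF_s$-measurable division which, for $s\geq1$, refines $\cP_{s-1}$ and is $w^s$-stable.
Let $b_k^s$ be random variables with values in $[0,1]$ such that
\begin{equation}\label{eq:moment}
\bE\Bigl[\exp\sum_{k\in I}b_k^s\Bigm|J,\cF_{s-1}\Bigr]\leq(1+2\sigma^2)^{|I|}
\end{equation}
for $1\leq s\leq m$ and all separated $I$.
Let $F_s$ be the piece of $\cP_s$ containing $J$, with $F_s=\emptyset$ if $J$ is discarded, and put
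\[
c_s=\sum_{k\in F_s}\frac{w_k^s}{w^s(F_s)}\,b_k^s .
\]
Then $\bE c_s\leq C\eta$ for some $s\in\{1,\ldots,m\}$.
\end{theorem}

\begin{proof}
When $F_s\neq\emptyset$, let $\bar w^s$ be the normalized restriction of $w^s$ to $F_s$.
It is the conditional law of $J$ given $\cF_s$ and $F_s$, and these data also determine $F_0,\ldots,F_{s-1}$.
We will use the Gibbs variational inequality
\begin{equation}\label{eq:gibbs}
\int f\,d\mu\leq\KL(\mu\|\nu)+\log\int e^f\,d\nu
\end{equation}
for probability measures on a finite set, where $\KL$ is relative entropy.
Call a piece $F$ \emph{small} if $r(F)<R$, and \emph{large} otherwise.

\emph{Small pieces.}
Let $s_0$ be the first $s\geq0$, if there is one, for which $F_s$ is a small piece.
If $s>s_0$ and $F_s\neq\emptyset$, then \eqref{eq:gibbs} gives
\[
c_s\leq\KL(\bar w^s\|\bar w^{s-1})+\sum_{k\in F_{s-1}}\bar w_k^{s-1}(e^{b_k^s}-1).
\]
The last sum has expectation at most $2\sigma^2$ by \eqref{eq:moment}.
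On the event considered, the relative entropy has the same integral as $i_{s-1}-i_s$, where $i_s=-\log\bar w^s_J\geq0$.
These differences add up to at most $i_{s_0}$.
On the event $s_0=s$, the conditional expectation of $i_s$ given $\cF_s$ and $F_s$ is the entropy of $\bar w^s$, which is at most $\log|F_s|\leq(R+1)\log D$.
As $c_{s_0}\leq1$, we obtain
\begin{equation}\label{eq:small}
\sum_{s=1}^m\bE[c_s;\,F_s\text{ is a small piece}]\leq1+(R+1)\log D+2m\sigma^2 .
\end{equation}

\emph{The kernels change slowly.}
Let $p_s$ and $q^s_{kl}$ be associated with $\cP_s$ and $w^s$.
Put $\kappa^s_k=\KL(p_s(k,\cdot)\|p_{s-1}(k,\cdot))$ if $k$ is not discarded in $\cP_s$, and $\kappa_k^s=0$ otherwise.
The support of $p_s(k,\cdot)$ is contained in that of $p_{s-1}(k,\cdot)$.
From $\KL(\mu\|\nu)\leq\sum(\mu-\nu)^2/\nu$ we get
\[
\kappa_k^s\leq7D^2\sum_{l\sim k}\bigl(p_s(k,l)-p_{s-1}(k,l)\bigr)^2
\leq2\sum_{l\sim k}\Bigl((q^s_{kl}-q_{kl}^{s-1})^2+1_{\{l\text{ is first discarded in }\cP_s\}}\Bigr)
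\]
whenever $k$ is not discarded in $\cP_s$.
Conditionally on $J\in\{k,l\}$, the sequence $(q^s_{kl})_s$ is a martingale with values in $[0,1]$.
Hence $\sum_s\bE[(q^s_{kl}-q_{kl}^{s-1})^2;\,J=k]\leq\bP(J\in\{k,l\})$.
Summing over $k$ and $l\sim k$, and noting that $J$ has at most $D$ neighbors that can be discarded, we find that
\begin{equation}\label{eq:slow}
\sum_{s=1}^m\bE\sum_{k\in F_s}\bar w^s_k\kappa_k^s=\sum_{s=1}^m\bE\kappa_J^s\leq6D .
\end{equation}

\emph{Large pieces.}
Fix $s\geq1$.
For a power of two $r\geq R$, let $\nu_r$ be the law of a path $\pi$ with $r^2$ terms that starts uniformly in the ball of radius $r$ about $J$ and moves according to $p_{s-1}$.
This law is determined by $J$ and $\cF_{s-1}$.
Put $\chi=D^2+1$ and
\[
Y_r=\int\exp\Bigl(\frac1\chi\sum_{k\in\pi}(b_k^s-2\sigma^2)\Bigr)\,d\nu_r(\pi),
\]
where each vertex visited by $\pi$ is counted once.
By greedy coloring, $\Lambda$ is a disjoint union of $\chi$ separated sets.
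Thus H\"older's inequality and \eqref{eq:moment} give $\bE Y_r\leq1$.

Suppose that $F_s$ is large and let $r=r(F_s)$.
Let $\mu$ be the law of the stationary path with $r^2$ terms that starts from $\bar w^s$ and moves according to $p_s$.
The ball of radius $r$ about $J$ contains $F_s$ and has at most $D^{r+1}$ vertices.
The chain rule for relative entropy therefore gives
\[
\KL(\mu\|\nu_r)\leq(r+1)\log D+r^2\sum_{k\in F_s}\bar w_k^s\kappa_k^s .
\]
Under $\mu$, the expected number of visits to $k$ is $r^2\bar w_k^s$.
By Lemma~\ref{lem:green} and the Markov property at the first visit, $r^2\bar w^s_k\leq Ca^{-2}\mu(k\in\pi)$.
Now \eqref{eq:gibbs}, applied to the exponent in $Y_r$, yields
\[
c_s\leq\frac{C}{a^2r^2}\int\sum_{k\in\pi}b_k^s\,d\mu(\pi)
\leq\frac C{a^2}\Bigl(2\sigma^2+\frac{2\chi\log D}{R}+\chi\sum_{k\in F_s}\bar w_k^s\kappa_k^s+\chi\frac{Y_r}{r^2}\Bigr).
\]
Bound $Y_r/r^2$ by its sum over all powers of two $r\geq R$, which has expectation at most $2/R^2$.
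Together with \eqref{eq:small} and \eqref{eq:slow}, this gives
\[
\frac1m\sum_{s=1}^m\bE c_s\leq C\Bigl(\frac{\sigma^2}{a^2}+\frac{D^2\log D}{a^2R}+\frac{D^3}{a^2m}+\frac{R\log D}{m}\Bigr).
\]
By \eqref{eq:param}, each of the four terms is at most $\eta$.
\end{proof}

\section{Uniform perturbation of almost commuting families}

Two more ingredients are needed.
The first is von Neumann's measurement with Gaussian pointers.
The point of the following lemma is that the error bounds at separated vertices multiply.
We identify an operator $T$ with $T\otimes1$ when no confusion can arise.

\begin{lemma}\label{lem:measure}
Let $A$ be $(G,\delta)$-commuting on $\cK$, and suppose that $\tau:=D\delta/(2\sigma)\leq\sigma$.
Fix an order on $\Lambda$ and define an isometry $W\colon\cK\to\cK\otimes L^2(\bR^\Lambda)$ by
\[
(W\xi)(y)=\Bigl(\prod_{k\in\Lambda}g_\sigma(y_k-A_k)\Bigr)\xi .
\]
Let $x_k$ be multiplication by the point of $[-1,1]$ nearest to $y_k$, and put $V_k=\frac14(A_k-x_k)^2$.
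Then $0\leq V_k\leq1$ and $\|A_kW-WA_k\|\leq\tau$ for all $k$.
For separated $I$, the operators $V_k$ with $k\in I$ commute, and
\[
W^*\Bigl(\prod_{k\in I}V_k\Bigr)W\leq\sigma^{2|I|}.
\]
\end{lemma}

\begin{proof}
Let $Q_k,P_k$ be position and momentum in the $k$-th variable, and let $U_k=e^{-iA_k\otimes P_k}$.
Then $W\xi=(\prod_lU_l)(\xi\otimes g_\sigma^{\otimes\Lambda})$.
We compute on $\cK$-valued Schwartz functions.
The commutator $[A_k,U_l]$ vanishes unless $l\sim k$.
In that case the Fourier transform turns it into multiplication by an operator valued function of $t\in\bR^\Lambda$ of norm at most $\delta|t_l|$.
Since $\|Pg_\sigma\|=1/(2\sigma)$, it follows that $\|A_kW-WA_k\|\leq\tau$.

In $\prod_{k\in I}(A_k-Q_k)W\xi$, move the factors $A_k-Q_k$ to the right, one at a time.
Passing a unitary $U_l$ with $l\sim k$ produces an extra term, in which $A_k-Q_k$ has disappeared and $U_l$ is replaced by $[A_k,U_l]$.
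On reaching $U_k$ we use $(A_k-Q_k)U_k=-U_kQ_k$, after which $Q_k$ passes freely to its Gaussian.
As $I$ is separated, $[A_k,U_l]$ commutes with $A_j$ and $Q_j$ for all $j\in I\setminus\{k\}$, and the neighbors $l$ used by different $k$ are distinct and lie outside $I$.
Each resulting term thus has norm at most $\|\xi\|$ times a product over $k\in I$, whose $k$-th factor is $\delta/(2\sigma)$ if $k$ used a neighbor and $\sigma$ otherwise.
Consequently,
\[
\Bigl\|\prod_{k\in I}(A_k-Q_k)W\Bigr\|\leq(\sigma+\tau)^{|I|}\leq(2\sigma)^{|I|}.
\]
Finally, $4V_k\leq(A_k-Q_k)^2$ in the joint functional calculus of the $A_k,Q_k$ with $k\in I$.
\end{proof}

The second ingredient lets us choose states independently on different pieces of a division, once the centers of their algebras have been observed.
Centers of commuting algebras play a similar role in the work of Bravyi and Vyalyi \cite{BV05}.

\begin{lemma}\label{lem:glue}
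Let $\cM_1,\ldots,\cM_n\subseteq\cB(\cK)$ be commuting von Neumann algebras with the same center $\cZ$.
Let $\Phi_i\colon\cM_i\to\cZ$ be unital positive $\cZ$-linear maps, and let $\zeta$ be a character of $\cZ$.
Then some state on $\cB(\cK)$ agrees with $\zeta\circ\Phi_i$ on $\cM_i$ for every $i$.
\end{lemma}

\begin{proof}
Suppose that $S\in\cM_i$ and $T\in\cM_i'$ are selfadjoint and $S+T\geq0$.
We claim that $\Phi_i(S)+T\geq0$.
For $t\in\bR$ and $e=1_{(-\infty,t]}(T)$ we have $(S+t)e\geq0$.
The normal representation $X\mapsto Xe$ of $\cM_i$ has kernel $\cM_i(1-z)$ for a projection $z\in\cZ$ with $z\geq e$.
Hence $(S+t)z\geq0$, so $(\Phi_i(S)+t)z\geq0$, and so $(\Phi_i(S)+t)e\geq0$.
Since $t$ is arbitrary and $\Phi_i(S)$ commutes with $T$, the claim follows.

Applying the claim $n$ times, we see that $\sum_iS_i\geq0$ implies $\sum_i\Phi_i(S_i)\geq0$ for selfadjoint $S_i\in\cM_i$.
Thus $\sum_iS_i\mapsto\sum_i\zeta(\Phi_i(S_i))$ is a well defined state on the operator system $\cM_1+\dots+\cM_n$, and it extends to $\cB(\cK)$.
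\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property.
Let $G$ be a finite graph with degrees at most $D$, and let $A$ be a $(G,\delta)$-commuting family on $\cH$.
Then there are commuting selfadjoint operators $B_k$ on $\cH^\infty$, with finite joint spectrum, such that
\[
\|A_k^\infty-B_k\|\leq CD\,\delta^{1/20}\quad\text{for all }k\in\Lambda .
\]
\end{theorem}

\begin{proof}
Put $\eta=(D^{18}\delta)^{1/10}$, so that $\sqrt\eta\leq D\delta^{1/20}$.
We may assume that $\eta\leq1/10$, for otherwise $B=0$ will do.
With the parameters \eqref{eq:param} and $\tau=D\delta/(2\sigma)$, we have
\begin{equation}\label{eq:sizes}
\tau/\sigma\leq144^2\eta^5\leq1,\qquad m\tau\leq144^4\sqrt\eta,\qquad\gamma\leq3\sqrt\eta .
\end{equation}
By Lemma~\ref{lem:minimax}, it suffices to establish \eqref{eq:goal} with $\alpha=C\sqrt\eta$ for a given family $\varphi$.
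Choose a faithful normal state $\psi$ on $\cB(\cH)$ and put
\[
\rho_k=\frac1c\sum_j(2D)^{-\operatorname{dist}(j,k)}\bigl(\varphi_j+\varphi_j(A_j\,\cdot\,A_j)+|\Lambda|^{-1}\psi\bigr),
\]
where $c$ is such that $\sum_k\rho_k(1)=1$.
Since $\sum_k(2D)^{-\operatorname{dist}(j,k)}\leq2$, we have $c\leq6$.
The $\rho_k$ are faithful, and
\begin{equation}\label{eq:prior}
\varphi_k\leq6\rho_k,\qquad\varphi_k(A_k\,\cdot\,A_k)\leq6\rho_k,\qquad\rho_l\leq2D\rho_k\ \text{ for }k\sim l .
\end{equation}

\emph{Step 1: Measuring and cutting.}
Let $\cK_s=\cH\otimes L^2((\bR^\Lambda)^s)$ and $\cN_s=\cB(\cH)\mathbin{\bar\otimes}L^\infty((\bR^\Lambda)^s)$.
A \emph{configuration} on $\cK_s$ consists of a von Neumann algebra $\cM\subseteq\cN_s$ with center $\cZ$, and a partition of $1$ into projections of $\cZ$ indexed by the divisions, subject to the following condition.
If $e_k\in\cZ$ is the projection on which $k$ is not discarded, then $e_k$ commutes with $A_k$, and $\cM$ is generated by $\cZ$ and the operators $e_kA_k$.
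We regard $\cZ$ as an $L^\infty$-space and the partition as a random division $\cP$.
Every projection of $\cZ$ below $e_k$ commutes with $A_k$.
In particular, $(e_kA_k)_k$ is $(G,\delta)$-commuting.

We construct configurations $(\cM_s,\cZ_s,\cP_s,e^s)$ on $\cK_s$ and isometries $W_s\colon\cK_{s-1}\to\cK_s$ for $s\leq m$.
To start, let $\cM_0$ be generated by $A$, and let $\cP_0$ consist of the connected components of $G$.
In round $s\geq1$, let $W_s$, $x^s_k$ and $V_k^s$ be given by Lemma~\ref{lem:measure} for the family $(e_k^{s-1}A_k)_k$.
Put $\bW_0=1$ and
\[
\bW_s=W_s\cdots W_1,\qquad\rho_k^s=\rho_k(\bW_s^*\,\cdot\,\bW_s).
\]
The functional $\rho_k^s$ is faithful on $\cN_s$, because $(\bW_s\xi)(y)$ is obtained from $\xi$ by applying an invertible operator.
Also $zW_s=W_sz$ for $z\in\cZ_{s-1}$, so $\rho_k^s$ and $\rho_k^{s-1}$ agree on $\cZ_{s-1}$.

Begin with the algebra $\cM_{s-1}\mathbin{\bar\otimes}L^\infty(\bR^\Lambda)$ and the division $\cP_{s-1}$, and repeat the following operation on the current configuration.
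Let $w_k\in\cZ$ be the density of $\rho_k^s|_\cZ$ with respect to $\sum_j\rho_j^s|_\cZ$.
Wherever there is a cheap set for $w$, take the first one in some fixed order, say $S\subseteq F$.
Discard $\partial S$, and replace $F$ by $S$ and, if it is nonempty, $F\setminus(S\cup\partial S)$.
This gives new projections $e_k'\leq e_k$ in $\cZ$.
Replace $\cM$ by the algebra generated by $\cZ$ and the $e_k'A_k$.
The result is a configuration whose center contains $\cZ$.

On the central projection where no cut is made, the algebra and the weights are unchanged, so no cut is made there later in this round.
Everywhere else the integer $\sum_{F\in\cP}|F|^2$ decreases.
The process therefore stops after at most $|\Lambda|^2$ operations.
We call the final configuration $(\cM_s,\cZ_s,\cP_s,e^s)$ and its weights $w^s$, and we define $w^0$ in the same way from $\cZ_0$.
The weights are strictly positive and tempered, $\cP_s$ is $w^s$-stable for $s\geq1$, and $x_k^s\in\cZ_s$.

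Little weight is discarded in this construction.
To see this, let $h(2^n)=\eta\sum_{0\leq i<n}2^{-i/4}\leq7\eta$.
Let $u_k\in\cZ$ equal $h(r(F))$ where $k$ lies in the piece $F$, and $1$ where $k$ is discarded.
A cut along $S$ changes $\sum_kw_ku_k$ by at most $w(\partial S)-\eta\,r(S)^{-1/4}w(S)\leq0$.
Hence $\sum_k\rho_k^s(u_k)$ never increases, within a round or between rounds, and
\begin{equation}\label{eq:discard}
\sum_k\rho_k^s(1-e_k^s)\leq7\eta\qquad(0\leq s\leq m).
\end{equation}

\emph{Step 2: Choosing a good round.}
Write $\cZ_m=L^\infty(\Omega)$.
Give $\Lambda\times\Omega$ the probability measure determined by $\bE[z;\,J=k]=\rho_k^m(z)$, where $J$ is the first coordinate.
Let $\cF_s$ be the $\sigma$-algebra generated by $\cZ_s$, so that $w_k^s=\bP(J=k\mid\cF_s)$.
Let $\Phi_j^s\colon\cM_s\to\cZ_s$ be the unital positive $\cZ_s$-linear map defined by
\[
\rho_j^s\bigl(z\,\Phi_j^s(T)\bigr)=\rho_j^s(zT)\qquad(z\in\cZ_s,\ T\in\cM_s).
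\]
The positive contraction $\widetilde V^s_k:=e_k^sV_k^s=\frac14e_k^s(A_k-x_k^s)^2$ belongs to $\cM_s$, and we put $b_k^s=\Phi_J^s(\widetilde V_k^s)$.

We verify \eqref{eq:moment}.
Let $I$ be separated.
The operators $\widetilde V_k^s$ with $k\in I$ commute.
For $I'\subseteq I$, the projection $\prod_{k\in I'}e_k^s$ commutes with every $V_k^s$ with $k\in I'$, and therefore $\prod_{k\in I'}\widetilde V_k^s\leq\prod_{k\in I'}V_k^s$.
For $0\leq z\in\cZ_{s-1}$, Jensen's inequality, the bound $e^t\leq1+2t$ on $[0,1]$ and Lemma~\ref{lem:measure} give
\begin{align*}
\rho_j^s\Bigl(z\exp\sum_{k\in I}\Phi_j^s(\widetilde V_k^s)\Bigr)
&\leq\rho_j^s\Bigl(z\exp\sum_{k\in I}\widetilde V_k^s\Bigr)\\
&\leq\sum_{I'\subseteq I}2^{|I'|}\rho_j^s\Bigl(z\prod_{k\in I'}V_k^s\Bigr)
\leq(1+2\sigma^2)^{|I|}\rho_j^s(z).
\end{align*}
This is \eqref{eq:moment}.
By Theorem~\ref{thm:posterior} there is $s\geq1$ with $\bE c_s\leq C\eta$.
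We fix this $s$, and drop it from the notation for $w$, $e$, $x$, $\Phi$ and $\widetilde V$.
For nonempty $F\subseteq\Lambda$ put $\Phi_F=\sum_{j\in F}\frac{w_j}{w(F)}\Phi_j$, and define
\[
v=\sum_{F\in\cP_s}\sum_{k\in F}w_k\Phi_F(\widetilde V_k)+\sum_kw_k(1-e_k)\in\cZ_s .
\]
The double sum is $\bE[c_s\mid\cF_s]$.
Together with \eqref{eq:discard}, this gives $\bE v\leq C\eta$.

\emph{Step 3: Moving the readings into $\Sp(A)$.}
Let $\zeta$ be a character of $\cZ_s$.
There is exactly one division $\cP$ whose projection $z\in\cZ_s$ satisfies $\zeta(z)=1$.
For $F\in\cP$, let $\cM_F$ be the von Neumann algebra on $z\cK_s$ generated by $z\cZ_s$ and the $zA_k$ with $k\in F$.
These algebras commute and together generate $z\cM_s$, so each of them has center $z\cZ_s$.
Lemma~\ref{lem:glue} gives a state $\omega$ on $\cB(z\cK_s)$ that agrees with $\zeta\circ\Phi_F$ on every $\cM_F$.
(If $\cP$ is empty, take any state.)

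Define a state on $\cB(\cH)$ by $\omega_0(T)=\omega(z(T\otimes1)z)$.
For $k\in F\in\cP$, the $\cZ_s$-linearity of $\Phi_F$ shows that
\[
\omega_0\bigl((A_k-\zeta(x_k))^2\bigr)=4\,\zeta\bigl(\Phi_F(\widetilde V_k)\bigr).
\]
For discarded $k$ the left hand side is at most $4$.
By Lemma~\ref{lem:repair}, some $\lambda\in\Sp(A)$ satisfies $\sum_k\zeta(w_k)(\lambda_k-\zeta(x_k))^2\leq8\zeta(v)$.
Since $\zeta$ was arbitrary, for a finite $\eta/4$-net $N\subseteq\Sp(A)$ we have
\[
\min_{\lambda\in N}\sum_kw_k(\lambda_k-x_k)^2\leq8v+\eta\quad\text{in }\cZ_s .
\]
A measurable choice of minimizer is a family $L$ in $\cZ_s$ with joint spectrum in $N$, and
\begin{equation}\label{eq:L}
\sum_k\rho_k^s\bigl((L_k-x_k)^2\bigr)\leq8\,\bE v+\eta\leq C\eta .
\end{equation}

\emph{Step 4: The final estimate.}
For $t\leq s$ put $Y_k^t=e_k^t(A_k\bW_t-\bW_tA_k)$.
Then $Y^0_k=0$, and with $A_k'=e_k^{t-1}A_k$ we have
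\[
Y_k^t=e_k^t\bigl((A_k'W_t-W_tA_k')\bW_{t-1}+W_tY_k^{t-1}\bigr).
\]
Thus $\|Y_k^s\|\leq m\tau$ by Lemma~\ref{lem:measure}.
With $W=\bW_s$, write
\[
L_kW-WA_k=(1-e_k)L_kW-(1-e_k)WA_k+e_k(L_k-x_k)W+e_k(x_k-A_k)W+Y_k^s .
\]
We estimate the five terms in the seminorm $(T_k)_k\mapsto(\sum_k\varphi_k(T_k^*T_k))^{1/2}$.
By \eqref{eq:prior} and \eqref{eq:discard}, each of the first two is at most $\sqrt{42\eta}$.
By \eqref{eq:prior} and \eqref{eq:L}, the third is at most $C\sqrt\eta$.
By Lemma~\ref{lem:measure} with $I=\{k\}$, the fourth is at most $2\sigma\leq\sqrt\eta$.
The last is at most $m\tau\leq C\sqrt\eta$ by \eqref{eq:sizes}.
This proves \eqref{eq:goal} with $\alpha=C\sqrt\eta$, and with it the theorem.
\end{proof}

\begin{corollary}\label{cor:main}
Let $G$ be a countable graph with degrees at most $D$, let $A$ be a $(G,\delta)$-commuting family on a separable Hilbert space $\cH$, and let $C^*(A)$ be the unital C*-algebra that it generates.
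\begin{enumerate}
\item There are a faithful representation $\pi$ of $C^*(A)$ on a separable Hilbert space and commuting selfadjoint operators $B_k$ on that space with $\sup_k\|\pi(A_k)-B_k\|\leq CD\delta^{1/20}$.
\item If $G$ is finite and $C^*(A)$ contains no nonzero compact operator, then $\pi$ can be taken to be the identity representation.
\end{enumerate}
Both statements, as well as Theorem~\ref{thm:main}, also hold with unitaries in place of the selfadjoint operators $A_k$ and $B_k$.
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm:main} to an increasing sequence of finite subsets that exhausts $\Lambda$.
For each $k$, the resulting sequence of approximants defines an operator $B_k$ on an ultrapower of $\cH^\infty$.
These operators commute, and they are within the stated distance of the constant sequences $(A_k^\infty)$.
Restrict to a separable subspace that contains $\cH^\infty$ and reduces both families.
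Under the hypothesis of (2), Voiculescu's theorem \cite{Voi76} says that $A\approx_\varepsilon A^\infty$ for every $\varepsilon>0$.

For unitaries, apply these results to the real and imaginary parts, whose commutation graph has degrees at most $2D$.
This gives commuting normal approximants.
Replacing each of them by its phase, with phase $1$ on the kernel, at most doubles the error.
\end{proof}

Part (2) applies to any finite collection of local observables in a representation of an infinite spin system, since an infinite dimensional simple unital C*-algebra meets the compacts trivially.

\begin{remark}\label{rem:lower}
The dependence on $D$ cannot be removed, and the exponent of $\delta$ cannot exceed $1/2$.
Let $X_k,Z_k$ be the Pauli matrices in the $k$-th factor of $(\mathbb C^2)^{\otimes D}$, let $0<t\leq1$, and put
\[
A_0=\frac tD\sum_{k=1}^DX_k,\qquad A_k=tZ_k\quad(1\leq k\leq D).
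\]
The graph is a star, and $\delta=2t^2/D$.
Suppose that, in some unital representation, $A$ is within $\varepsilon$ of a commuting selfadjoint family $B$.
Take a state $\omega$ that is multiplicative on $C^*(B)$ and has $\omega(B_0)\geq t-\varepsilon$.
Then $\omega(X_k)^2\leq1-\omega(Z_k)^2\leq\varepsilon^2/t^2$, so $t-2\varepsilon\leq\omega(A_0)\leq\varepsilon$.
Hence $\varepsilon\geq t/3=\sqrt{D\delta/18}$.
\end{remark}

Let us compare Theorem~\ref{thm:main} with earlier work.
The closest result for general operators is \cite[Theorem 1.1]{Lin24}.
It implies that the ampliations of $d$ selfadjoint contractions are within $\varepsilon$ of commuting ones, once the commutators are below an unspecified $\delta(d,\varepsilon)$.
Taking $G$ to be complete makes this threshold polynomial in $\varepsilon/d$.
The main gain, however, is that $d$ is replaced by the degree.
For $d=2$, Kachkovskiy and Safarov obtained the optimal exponent $1/2$ \cite{KS16}.
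Ogata's theorem \cite{Oga13} needs no ampliation, but concerns a fixed number of spatial averages.
Large families have been treated under strong hypotheses: Chao, Reichardt, Sutherland and Vidick round $d$ projections with error $8d\delta$ \cite[Theorem 3.2]{CRSV17}, and Faisal, Natarajan and Poremba round $2$-local qubit Hamiltonians to commuting ones of the same locality \cite{FNP26}.
In both cases each operator has a bounded number of eigenvalues, whereas ours may have arbitrary spectra.
On the other hand, we do not claim that the $B_k$ are local.
A minimax reduction followed by sequential measurements with posterior updates also appears in recent work on shadow tomography \cite{JHL26}, see also \cite{GPSTW26}, where the bounds grow polylogarithmically with the number of observables.

The theorems of \cite{HR95,Gao18,GS23} concern unbounded operators and have exponent $1/2$, so they are not special cases of ours.
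They rely on the commutators being scalar; in \cite{GS23}, it is the Stone--von Neumann theorem that makes the dilation go in both directions.
Here this role is played by $\Sp(A)$, and no uniqueness theorem is needed.
Corollary~\ref{cor:main}(1) thus gives a perturbation theorem with $d=\infty$ and operator valued commutators, at the price of a change of representation.
We do not know whether an ampliation suffices for infinite families.
Nor do we know whether the lower bound of order $\sqrt{D\delta}$ in Remark~\ref{rem:lower} is sharp.
An upper bound of that order would be invariant under scaling, and would be the natural starting point for treating unbounded operators.

\end{document}
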